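\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[margin=25mm,a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand\eps{\varepsilon}
\newcommand\R{\mathbf R}
\newcommand\bB{\mathbf B}
\newcommand\bk{\bm\kappa}
\newcommand\dd{\,\mathrm d}
\newcommand\cA{\mathcal A}\newcommand\cD{\mathcal D}\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}\newcommand\cJ{\mathcal J}\newcommand\cL{\mathcal L}
\newcommand\cN{\mathcal N}\newcommand\cO{\mathcal O}\newcommand\cP{\mathcal P}
\newcommand\cS{\mathcal S}\newcommand\cT{\mathcal T}\newcommand\cU{\mathcal U}
\newcommand\cY{\mathcal Y}
\newcommand\Tp{\mathcal T_\parallel}
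\newcommand\app{{\rm app}}\newcommand\ini{{\rm in}}
\newcommand\one{\mathbf 1}
\DeclareMathOperator\Div{div}\DeclareMathOperator\Curl{curl}
\DeclareMathOperator\sgn{sgn}\DeclareMathOperator\Loss{Loss}

\title[The bounce-averaged limit of the Vlasov--Poisson system]{Long-time asymptotics of the three dimensional Vlasov--Poisson system in a strong magnetic field: the bounce-averaged limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the three dimensional Vlasov--Poisson system, with Coulomb interaction and an external magnetic field of size $1/\eps$, over the times of order $1/\eps$ on which particles drift across field lines. We consider trapped plasmas whose distribution decreases with energy at fixed field line and magnetic moment. For these we derive the nonlinear bounce-averaged kinetic equation, and we prove that this equation has unique local smooth solutions. We assume no symmetry and no smallness of the self-consistent field, and the estimates hold for all renormalized weak solutions satisfying the energy inequality. When field lines end on the wall, as in a mirror machine, convergence holds for data independent of $\eps$, at the optimal rate $\eps$. In general geometry, including the magnetic wells of toroidal devices, we obtain an error $\eps^2$ for data prepared to first order. The proof rests on a modulated energy built from approximate Casimir invariants.
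\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A charged particle caught in a magnetic trap moves on three time scales. If the field has size $1/\eps$, the particle gyrates around a field line with a period of order $\eps$. It bounces between two mirror points with a period of order $1$. Finally it drifts from line to line over times of order $1/\eps$. Confinement is decided on this last scale.

Physicists describe the drift scale by averaging twice. The gyration leaves an invariant, the magnetic moment $\mu$, and the bounce motion leaves another, the longitudinal action $J$. What remains is a planar Hamiltonian flow on the set of field lines \cite{Gardner59,NT}. Coupled with an equation for the electric potential, this gives the bounce-averaged kinetic models used for mirrors, for dipoles and for trapped-particle turbulence in tokamaks \cite{FH,DGBG}.

For one particle in given fields this picture has rigorous foundations \cite{Arnold,BS}. Much less is known for a collisionless plasma that creates its own field. The nonlinear results that reach the drift scale concern essentially planar dynamics, with straight field lines and no bounce motion \cite{GSR,Brenier00,SR,Miot,Bostan19}. In three dimensions, short-time and linear asymptotics go back to \cite{FS,Bostan10}, and long times have been studied for collisional plasmas \cite{BV}. Filbet and Rodrigues \cite{FR} treat arbitrary geometry at second order on times of order $1$, for given fields and for a smoothed Vlasov--Poisson system. They reach times $1/\eps$ in three dimensions for a linear, axi-symmetric problem with a purely toroidal field. Degond and Filbet \cite{DF} derive formally, for straight field lines, a long-time limit of the three dimensional Vlasov--Poisson system. It is a drift equation constrained by stationarity along the lines, and they point out that the existence of solutions to it is open. At fixed $\eps$, global classical solutions in $\R^3$ have been obtained recently in \cite{Wu}, with bounds that depend on the size of the magnetic field. To our knowledge, no bounce-averaged model has been derived from self-consistent three dimensional dynamics.

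The obstacle is that the parallel dynamics, which has to be averaged out, is itself a nonlinear Vlasov--Poisson dynamics with a coupling of order one. A stability estimate with growth rate of order one gives a factor $e^{C/\eps}$ on the drift scale. One therefore needs nonlinear stability of a family of inhomogeneous parallel equilibria that is slowly deformed by the drifts.

We prove such a statement for the Coulomb interaction in a bounded vessel with an absorbing wall. The plasma is made of trapped particles, and its distribution decreases with energy at fixed field line and magnetic moment. We obtain
\begin{enumerate}
\item local existence and uniqueness of smooth solutions to the nonlinear bounce-averaged system, for large data;
\item convergence to that system on the drift scale, at the optimal rate $\eps$ and for data independent of $\eps$, when field lines end on the wall;
\item a second-order description on the drift scale, for prepared data, with no assumption on the field outside the wells that hold the plasma.
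\end{enumerate}

Our method does not follow characteristics. It combines the energy--Casimir method \cite{Gardner63,Rein} with modulated energies, as was done for the hydrostatic limit in \cite{Brenier03} and for the one dimensional quasineutral limit in \cite{HKH}. Here the Casimirs must depend on time, on the field line and on $\mu$, and the last two are only approximately conserved. In particular the unknown error on the electric field changes $\mu$ at a rate that is too large by a factor $1/\eps$. We remove this term by a correction that depends on the error itself, and we recover the resulting loss of one derivative by elliptic regularity. This correction is only possible at bounded velocities, so the Casimirs have to be cut off. When field lines end on the wall, an escape function turns the loss of untrapped particles into a dissipation that absorbs most of the cut-off error.

\section{Definitions and main results}

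Let $\Omega\subset\R^3$ be a bounded smooth domain, $\bB\in C^\infty(\overline\Omega;\R^3)$ a divergence-free field and $V\in C^\infty(\overline\Omega)$ a given potential, which accounts for electrodes and background charges. Let $G$ be the inverse of $-\Delta$ with homogeneous Dirichlet conditions. We measure time in \emph{drift units}, so that $t\in[0,T]$ corresponds to an original time in $[0,T/\eps]$. The system is
\begin{equation}\label{VP}
\left\{\begin{aligned}
&\eps\,\partial_tf^\eps+v\cdot\nabla_xf^\eps+\Big(E^\eps+\frac{v\wedge\bB}{\eps}\Big)\cdot\nabla_vf^\eps=0\quad\text{in }\Omega\times\R^3,\\
&E^\eps=-\nabla\phi^\eps,\qquad\phi^\eps=V+G\rho^\eps,\qquad\rho^\eps=\int_{\R^3}f^\eps\dd v,
\end{aligned}\right.
\end{equation}
with $f^\eps(0)=f_\ini$ and no incoming particles at the wall.

\subsection{Weak solutions}

Let $\mathbf n$ be the outward normal, $\Sigma_+=\{(x,v)\in\partial\Omega\times\R^3:v\cdot\mathbf n>0\}$ and $\dd\sigma=v\cdot\mathbf n\dd S\dd v$. Set
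\[
\cL^\eps=\partial_t+\eps^{-1}(v\cdot\nabla_x+E^\eps\cdot\nabla_v)+\eps^{-2}(v\wedge\bB)\cdot\nabla_v .
\]

\begin{definition}\label{d:weak}
Let $f_\ini\ge0$ be bounded, with finite mass and kinetic energy. A \emph{weak solution} is a function $f^\eps\in C([0,T];L^1)$ with $f^\eps(0)=f_\ini$, together with a trace $f_+$ on $(0,T)\times\Sigma_+$, both with values in $[0,\|f_\ini\|_{L^\infty}]$, such that:

(i) for a.e.\ $t$,
\begin{equation}\label{energy}
\Big[\iint\big(\tfrac12|v|^2+V\big)f^\eps+\frac12\int\rho^\eps G\rho^\eps\Big]_0^t+\frac1\eps\int_0^t\!\!\int_{\Sigma_+}\big(\tfrac12|v|^2+V\big)f_+\dd\sigma\le0 ;
\end{equation}

(ii) for all $t$, all $\beta\in C^1(\R)$ with $\beta(0)=0$, and all $\psi\in C^1([0,T]\times\overline\Omega\times\R^3)$ independent of $v$ for large $|v|$,
\begin{equation}\label{green}
\Big[\iint\beta(f^\eps)\psi\Big]_0^t+\frac1\eps\int_0^t\!\!\int_{\Sigma_+}\beta(f_+)\psi\dd\sigma=\int_0^t\!\!\iint\beta(f^\eps)\,\cL^\eps\psi .
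\end{equation}
\end{definition}

Such solutions exist globally in time. The classical construction \cite{BA,Weckler} is unaffected by a smooth magnetic force, which is divergence-free and does no work; see also \cite{Guo}. The renormalized form \eqref{green} follows from $E^\eps\in L^\infty_tW^{1,5/3}_x$ by the trace theory of \cite{Mischler,Boyer}. We denote the mass absorbed by the wall by
\[
\Loss^\eps(t)=\iint f_\ini-\iint f^\eps(t)=\frac1\eps\int_0^t\!\!\int_{\Sigma_+}f_+\dd\sigma .
\]

\subsection{Slow variables and the asymptotic model}

Where $\bB\ne0$ we write
\[
B=|\bB|,\qquad b=\bB/B,\qquad p=v\cdot b,\qquad u=v-p\,b,\qquad\mu=\frac{|u|^2}{2B}.
\]
A \emph{flux tube} is the image $\cO\subset\overline\Omega$ of a smooth embedding $(y,s)\mapsto X(y,s)$ of a set $\{y\in\cD,\ s_-(y)\le s\le s_+(y)\}$, with $\cD\subset\R^2$ open and $s_-<s_+$ smooth, such that
\begin{equation}\label{clebsch}
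\bB=\nabla y_1\wedge\nabla y_2\neq0,\qquad\partial_sX=b\qquad\text{in }\cO .
\end{equation}
Thus $y$ labels field lines and $s$ is arclength. Such Clebsch coordinates exist around any simple arc of field line in $\Omega$ on which $\bB\neq0$. The tube is \emph{open-ended} if both ends $X(y,s_\pm(y))$ lie on $\partial\Omega$ and $\bB$ is transverse to the wall there. We fix a flux tube from now on.

Given a smooth potential $\phi$, set
\[
N(y,\mu,s)=\mu B+\phi,\qquad H=\tfrac12|v|^2+\phi=\tfrac12p^2+N .
\]
A triple $(y,\mu,h)$ is \emph{trapped} if $\{s:N(y,\mu,s)\le h\}$ is a nonempty compact subinterval of $(s_-,s_+)$ on which $\partial_sN$ has a single zero $s_b$, and $\partial_s^2N(s_b)>0$. The longitudinal action is
\[
\cJ(y,\mu,h)=2\int_{s_-}^{s_+}\sqrt{2(h-N)_+}\dd s .
\]
It is strictly increasing for $h\ge\min_sN$, and we denote its inverse by $J\mapsto\cH(y,\mu,J)$. Both $\cJ$ and $\cH$ depend on $\phi$.

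Fix a nonincreasing function $\chi\in C^\infty(\R)$ that vanishes on $[0,\infty)$. We look for distributions of the form $\chi(\Theta(y,\mu,J))$, which is a convenient way to describe the edge of their support. In the original variables they read
\begin{equation}\label{F}
F=\chi(\Theta_0),\qquad\Theta_0(x,v)=\Theta\big(y,\mu,\cJ(y,\mu,H)\big),
\end{equation}
with $\Theta_0=2$ for $x\notin\cO$. With $\nabla_y^\perp=(-\partial_{y_2},\partial_{y_1})$, the \emph{bounce-averaged system} is
\begin{align}
&\partial_t\Theta+\nabla_y^\perp\cH\cdot\nabla_y\Theta=0,\label{BA}\\
&\phi=V+G\rho,\qquad\rho=\int_{\R^3}F\dd v.\label{Poisson}
\end{align}
The distribution $\chi(\Theta)$ also solves \eqref{BA}, in which $\mu$ and $J$ are parameters. The velocity $\nabla_y^\perp\cH$ is the bounce average of the electric, gradient and curvature drifts. Equation \eqref{Poisson} is nonlinear and nonlocal in $\phi$. We set $E=-\nabla\phi$.

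\begin{definition}\label{d:mono}
A \emph{monotone state} is a pair $\Theta\in C^\infty(\cD\times[0,\infty)^2)$, $\phi\in C^\infty(\overline\Omega)$ satisfying \eqref{Poisson}, such that $\Theta=2$ outside a compact set and, on $\{\Theta\le1\}$,
\begin{equation}\label{TM}
(y,\mu,\cH(y,\mu,J))\text{ is trapped},\qquad\partial_J\Theta>0 .
\end{equation}
A \emph{monotone solution} on $[0,T]$ is a smooth family of monotone states, with a common compact set, that solves \eqref{BA} on $\{\Theta\le1\}$.
\end{definition}

\begin{theorem}\label{t:LWP}
Every monotone state is the initial value of a monotone solution on some interval $[0,T]$, $T>0$. Two monotone solutions with the same initial state have the same $F$ and $\phi$ on their common interval of existence.
\end{theorem}

\subsection{First-order asymptotics in open-ended geometry}

The following statement covers mirror machines of arbitrary shape and dipole fields with an absorbing surface. It applies in particular to the $\eps$-independent datum $f_\ini=F(0)$.

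\begin{theorem}\label{t:1}
Let $(\Theta,\phi)$ be a monotone solution on $[0,T]$ in an open-ended tube, and let $M_0>0$. There are positive constants $\eps_0,c_0,C$ with the following property. If $\eps\le\eps_0$, $0\le f_\ini\le M_0$ and
\[
\delta_0:=\iint(1+|v|^2)\,|f_\ini-F(0)|\dd x\dd v\le c_0\,\eps^{4/5},
\]
then every weak solution of \eqref{VP} satisfies, for a.e.\ $t\in[0,T]$,
\[
\|f^\eps(t)-F(t)\|_{L^2}^2+\|E^\eps(t)-E(t)\|_{L^2}^2+\Loss^\eps(t)\le C\,(\eps^2+\delta_0).
\]
\end{theorem}

The rate cannot be improved.

\begin{proposition}\label{p:sharp}
In Theorem~\ref{t:1}, assume that $f_\ini=F(0)$ and that $\rho$ is not constant in time. Then $\|f^\eps-F\|_{L^\infty(0,T;L^2)}\ge c\,\eps$ for some $c>0$ and all small $\eps$.
\end{proposition}

\subsection{Second-order asymptotics in general geometry}

We now let the tube be arbitrary. It may be a neighborhood of a family of wells in a tokamak or a stellarator, and nothing is assumed on $\bB$ elsewhere. Proposition~\ref{p:app} below constructs an explicit smooth corrector $\Theta_1$, odd in $v$, which accounts for the Larmor radius and for the width of bounce orbits. We set $F^{[1]}=\chi(\Theta_0+\eps\Theta_1)$.

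\begin{theorem}\label{t:2}
Let $(\Theta,\phi)$ be a monotone solution on $[0,T]$ in any flux tube, and let $M_0>0$. There are positive constants $\eps_0,c_0,C$ with the following property. If $\eps\le\eps_0$, $0\le f_\ini\le M_0$ and
\[
\delta_1:=\iint(1+|v|^2)\,|f_\ini-F^{[1]}(0)|\dd x\dd v\le c_0\,\eps^3,
\]
then every weak solution of \eqref{VP} satisfies, for a.e.\ $t\in[0,T]$,
\[
\|f^\eps(t)-F^{[1]}(t)\|_{L^2}^2+\|E^\eps(t)-E(t)\|_{L^2}^2+\Loss^\eps(t)\le C\,(\eps^4+\delta_1).
\]
If the tube is open-ended, it is enough that $\delta_1\le c_0\,\eps^{4/5}$.
\end{theorem}

\subsection{Further comments}

Monotone states are easy to produce and need not be small. Take any $\chi$ and any smooth pair $(\Theta,\phi)$ as in Definition~\ref{d:mono}, ignoring \eqref{Poisson}, and choose $V=\phi-G\rho$. When $V$ is prescribed and \eqref{TM} holds for $\phi=V$, the implicit function argument of Section~\ref{s:LWP}, used at fixed time, solves \eqref{Poisson} for small multiples of $\chi$.

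In the convergence theorems $T$ is any time up to which the monotone solution exists. Since the drift velocity depends on $J$, monotonicity may be lost in finite time. We expect that some stability condition is necessary, because a two-stream instability would develop on the bounce scale, but we do not prove this. If the monotone solution is stationary, the constants of Proposition~\ref{p:main} do not depend on $T$. The estimates then hold with a factor $e^{Ct}$ up to $t\le c|\log\eps|$, provided $\delta_0$, respectively $\delta_1$, lies below its threshold by a positive power of $\eps$.

Our results do not cover passing particles, crossings of separatrices, or data at a distance of order one from a parallel equilibrium.

\section{Elimination of the fast motions}\label{s:elim}

Fix a monotone solution. The transport operator associated with its field is
\[
\cL=\partial_t+\eps^{-1}\cT+\eps^{-2}\cG,\qquad\cT=v\cdot\nabla_x+E\cdot\nabla_v,\qquad\cG=(v\wedge\bB)\cdot\nabla_v .
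\]
In this section we build a function $\Theta_\app$ close to $\Theta_0$ with $\cL\Theta_\app=O(\eps^2)$. We use freely that a smooth rotation-invariant function on $\R^2$, with parameters, is a smooth function of the squared radius \cite{Whitney}. For $\lambda\le1$ we write $\cN_\lambda=\{\Theta_0\le\lambda\}$. This is a compact set of points $(t,x,v)$ with $x$ interior to the tube, and we use the same notation for its time slices.

\subsection{Bounce variables}\label{s:bounce}

By compactness, a trapped triple stays trapped under small changes of $(y,\mu,h)$, with $h\ge\min_sN$, and under $C^2$-small changes of $\phi$. Let $N_b=N(s_b)$. In the well, the function
\begin{equation}\label{morse}
\xi=(s-s_b)\Big(2\int_0^1(1-\lambda)\,\partial_s^2N\big(s_b+\lambda(s-s_b)\big)\dd\lambda\Big)^{1/2}
\end{equation}
is smooth and satisfies $\partial_s\xi>0$ and $N=N_b+\xi^2/2$. Put $\eta=(\xi,p)$ and $a(\xi)=\partial s/\partial\xi$. Then $H=N_b+|\eta|^2/2$. Since $\cJ$ is the area enclosed by the orbit in the $(s,p)$ plane,
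\begin{equation}\label{zeta}
\cJ(y,\mu,H)=\pi|\zeta|^2,\qquad\zeta=\eta\,\Big(\frac1\pi\int_{|\eta'|\le1}a(\eta\cdot\eta')\dd\eta'\Big)^{1/2}.
\end{equation}
The map $\eta\mapsto\zeta$ is a smooth radial diffeomorphism. Hence $\cJ$ and $\cH$ are smooth down to the bottom of the wells.

The bounce motion is generated by
\[
\Tp=p\,\partial_s-\partial_sN\,\partial_p=a^{-1}(p\,\partial_\xi-\xi\,\partial_p).
\]
Let $\mathsf R_\vartheta$ be the rotation generated by $p\,\partial_\xi-\xi\,\partial_p$. The bounce period and the bounce average are the smooth functions
\[
\tau=\int_0^{2\pi}a\circ\mathsf R_\vartheta\dd\vartheta,\qquad\langle g\rangle=\frac1\tau\int_0^{2\pi}(ag)\circ\mathsf R_\vartheta\dd\vartheta .
\]
If $\langle g\rangle=0$, then $K=\frac1{2\pi}\int_0^{2\pi}\vartheta\,(ag)\circ\mathsf R_\vartheta\dd\vartheta$ is a smooth solution of $\Tp K=g$. If moreover $g$ is even in $p$, the odd part of $K$ is the only odd solution. If $g$ is odd in $p$, then $\langle g\rangle=0$ automatically. Finally, differentiating the definition of $\cJ$ shows that, for any variation $\dot N$ of $N$,
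\begin{equation}\label{var}
\partial_h\cJ=\tau,\qquad\dot\cJ=-\tau\langle\dot N\rangle\ \text{ at fixed }h,\qquad\dot\cH=\langle\dot N\rangle\ \text{ at fixed }J .
\end{equation}

\subsection{Elimination of the gyration}

The operator $\cG$ is $B$ times the generator of rotations of $v$ around $b$. Let $\Pi$ be the average over these rotations, and $\cG^{-1}$ the inverse of $\cG$ on functions of zero average. Both preserve smoothness and parity in $v$, whereas $\cT$ reverses parity. Set
\[
\bk=(b\cdot\nabla)b,\qquad q=u\cdot(u\cdot\nabla)b-\mu B\Div b,\qquad Q=-\nabla N-p^2\bk,
\]
with $\nabla N$ taken at fixed $\mu$. Since $\Pi(u\otimes u)=\mu B(\mathrm{Id}-b\otimes b)$, the function $q$ is a pure second harmonic in the gyration angle. From $\Div b=-b\cdot\nabla B/B$ we get
\begin{equation}\label{Tpmu}
\cT p=-b\cdot\nabla N+p\,u\cdot\bk+q,\qquad B\,\cT\mu=u\cdot Q-p\,q .
\end{equation}
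In particular $\Pi\cT g=\Tp g$ for every gyration-invariant function $g(x,p,\mu)$.

The next lemma is a form of the classical guiding-center computation \cite{Gardner59,Littlejohn}. We give a short proof.

\begin{lemma}\label{l:gyro}
For every smooth $g=g(t,y,\mu,H)$ there is a smooth function $g^\sharp$, odd in $v$ and linear in $(\nabla_yg,\partial_\mu g)$, such that
\[
\cG g^\sharp=-\cT g,\qquad\Pi\cT g^\sharp=\nabla_y^\perp N\cdot\nabla_yg .
\]
\end{lemma}

\begin{proof}
\emph{The labels.} Let $X_i=\partial_{y_i}X$ and $y^\sharp=(v\cdot X_2,-v\cdot X_1)$. By \eqref{clebsch}, $\bB\wedge X_2=-\nabla y_1$ and $\bB\wedge X_1=\nabla y_2$. Thus $\cG y^\sharp=-\cT y$. The coordinate fields $X_i$ and $b$ commute, so $b\cdot(b\cdot\nabla)X_i=b\cdot(X_i\cdot\nabla)b=0$. Moreover $\Div X_i=-\partial_{y_i}B/B$, because $\dd x=B^{-1}\dd y\dd s$. Hence
\[
\Pi\cT(v\cdot X_i)=E\cdot X_i+\mu B\Div X_i=-\partial_{y_i}N,
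\]
that is, $\Pi\cT y^\sharp=\nabla_y^\perp N$.

\emph{The magnetic moment.} Let
\[
\ell=-\cG^{-1}\cT\mu=B^{-2}(v\wedge b)\cdot Q+B^{-1}p\,\cG^{-1}q .
\]
The field $\cT$ is divergence-free, and Lebesgue measure averages to $2\pi B\dd x\dd p\dd\mu$. Testing against gyration-invariant functions therefore gives
\[
B\,\Pi\cT\ell=\Div_x\big(B\,\Pi(\ell v)\big)+\partial_p\big(B\,\Pi(\ell\,\cT p)\big)+\partial_\mu\big(B\,\Pi(\ell\,\cT\mu)\big).
\]
We have $\Pi(\ell\,\cT\mu)=-\Pi(\ell\,\cG\ell)=0$, and likewise $\Pi(q\,\cG^{-1}q)=0$. By \eqref{Tpmu} and the orthogonality of different harmonics,
\[
B\,\Pi(\ell v)=\mu\,b\wedge Q,\qquad B\,\Pi(\ell\,\cT p)=-p\mu\,\bk\cdot(b\wedge\nabla N).
\]
Let $\alpha=b\cdot\Curl b$, so that $\Curl b=\alpha b+b\wedge\bk$. Then
\[
\Div(b\wedge\nabla N)+\bk\cdot(b\wedge\nabla N)=\alpha\,b\cdot\nabla N,\qquad\Div(b\wedge\bk)=-B\,b\cdot\nabla(\alpha/B).
\]
It follows that
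\[
\Pi\cT\ell=\mu\big(p^2\,b\cdot\nabla(\alpha/B)-(\alpha/B)\,b\cdot\nabla N\big)=\Tp(\mu p\alpha/B).
\]
So $\mu^\sharp=\ell-\mu p\alpha/B$ is odd in $v$ and satisfies $\cG\mu^\sharp=-\cT\mu$ and $\Pi\cT\mu^\sharp=0$.

\emph{The general case.} Write $z=(y_1,y_2,\mu)$ and set $g^\sharp=\sum_i\partial_{z_i}g\;z_i^\sharp$. Since $\cT H=0$, we have $\cG g^\sharp=-\cT g$. The terms of $\cT g^\sharp$ that contain second derivatives of $g$ add up to $-\frac12\cG\big(\sum_{i,j}\partial_{z_i}\partial_{z_j}g\;z_i^\sharp z_j^\sharp\big)$, which has zero average.
\end{proof}

\subsection{Elimination of the bounce motion}

\begin{proposition}\label{p:app}
There are smooth functions $\Theta_1,\Theta_2,\Theta_3$ on $\cN_1$, with $\Theta_1$ odd in $v$ and $\cG\Theta_1=-\cT\Theta_0$, such that $\Theta_\app=\Theta_0+\eps\Theta_1+\eps^2\Theta_2+\eps^3\Theta_3$ satisfies
\[
\cL\Theta_\app=O(\eps^2).
\]
For small $\eps$, the function $F_\app=\chi(\Theta_\app)$ is supported in $\cN_{1/4}$. Its density $\rho_\app$ and its current $j_\app=\int vF_\app\dd v$ satisfy, in $L^\infty$,
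\begin{equation}\label{res}
\rho_\app-\rho=O(\eps^2),\qquad\mathfrak r:=\partial_t\rho+\eps^{-1}\Div j_\app=O(\eps^2).
\end{equation}
\end{proposition}

\begin{proof}
Write $\Theta_0=g(t,y,\mu,H)$ with $g=\Theta(t,y,\mu,\cJ)$. By Lemma~\ref{l:gyro},
\[
Z:=\partial_t\Theta_0+\Pi\cT g^\sharp=\partial_tg+\partial_t\phi\,\partial_Hg+\nabla_y^\perp N\cdot\nabla_yg .
\]
By \eqref{var},
\[
\partial_tg=\partial_t\Theta-\tau\partial_J\Theta\,\langle\partial_t\phi\rangle,\qquad\partial_Hg=\tau\partial_J\Theta,\qquad\nabla_yg=\nabla_y\Theta-\tau\partial_J\Theta\,\langle\nabla_yN\rangle,
\]
and $\langle\nabla_yN\rangle=\nabla_y\cH$. Hence
\[
\langle Z\rangle=\partial_t\Theta+\nabla_y^\perp\cH\cdot\nabla_y\Theta=0 .
\]
As $Z$ is even in $p$, there is a unique $K_1$, odd in $p$, with $\Tp K_1=-Z$. Set
\[
\Theta_1=g^\sharp+K_1,\qquad\widetilde\Theta_2=-\cG^{-1}(\partial_t\Theta_0+\cT\Theta_1).
\]
Then $\Theta_1$ is odd and $\widetilde\Theta_2$ is even in $v$. So $\Pi(\partial_t\Theta_1+\cT\widetilde\Theta_2)$ is odd in $p$, and it equals $-\Tp K_2$ for some smooth $K_2$. With $\Theta_2=\widetilde\Theta_2+K_2$ and $\Theta_3=-\cG^{-1}(\partial_t\Theta_1+\cT\Theta_2)$ we obtain
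\[
\cL\Theta_\app=\eps^2(\partial_t\Theta_2+\cT\Theta_3)+\eps^3\partial_t\Theta_3 .
\]
Next, $F_\app=F+\eps\chi'(\Theta_0)\Theta_1+O(\eps^2)$ in $C^1$, and the middle term is odd in $v$. Thus $\rho_\app-\rho=O(\eps^2)$ in $C^1$. Finally $\mathfrak r=\partial_t(\rho-\rho_\app)+\int\cL F_\app\dd v$.
\end{proof}

\section{A modulated energy}\label{s:energy}

We write $A\lesssim A'$ when $A\le CA'$ with $C$ depending only on the monotone solution, the geometry and $M_0$. Throughout, $\eps$ is small in terms of these data, and $\cN=\cN_{1/4}$.

Let $\theta_*=\min(0,\min\Theta)$ and $I=[\theta_*-1,0]$. Changing $\chi$ on $(-\infty,\theta_*-\frac12)$ affects none of $F$, $F^{[1]}$, $F_\app$. We may therefore assume $\chi(\theta_*-1)\ge M_0$. Let $\dd\nu=-\chi'(\theta)\dd\theta$ on $I$.

\subsection{Approximate Casimirs}

For each $\theta\in I$ we build a weight that vanishes on the level set $\{\Theta_\app=\theta\}$. At leading order it is the energy $H$ minus a function of $(t,y,\mu)$, which is the energy of that level set. Let $M=1+\sup|\phi|$.

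\begin{lemma}\label{l:e}
There is a smooth function $e(t,y,\mu,\theta)$, defined for $\theta\in I$ and equal to $-M$ outside a compact set of $(y,\mu)$, such that
\[
H-e=m\,(\Theta_0-\theta)\ \text{ on }\cN_{1/2},\qquad H-e>0\ \text{ elsewhere in }\cO\times\R^3,
\]
where $m=m(t,y,\mu,H,\theta)$ is smooth and positive.
\end{lemma}

\begin{proof}
Let $\Theta_b=\Theta|_{J=0}$. By \eqref{TM}, for fixed $(t,y,\mu)$ the set $\{J:\Theta\le1\}$ is either empty or an interval $[0,J_{\max}]$ on which $\Theta$ increases from $\Theta_b$ to $1$. Where $\Theta_b<1$, define $e_1$ for $\Theta_b\le\theta\le1$ by
\[
e_1\big(t,y,\mu,\Theta(t,y,\mu,J)\big)=\cH(t,y,\mu,J).
\]
It is smooth, $\partial_\theta e_1>0$, and $e_1=N_b$ at $\theta=\Theta_b$. Extend $\partial_\theta e_1$ as a smooth positive function to $\theta_*-1\le\theta\le1$, and extend $e_1$ by integration from $\Theta_b$.

Let $\omega$ be a cut-off with values in $[0,1]$, equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[\frac34,\infty)$. Set $e=\omega(\Theta_b)e_1-(1-\omega(\Theta_b))M$. On $\cN_{1/2}$ we have $e=e_1$ and $H=e_1(\Theta_0)$. This gives the first claim, with $m=\int_0^1\partial_\theta e_1(\theta+\lambda(\Theta_0-\theta))\dd\lambda$.

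Consider a point outside $\cN_{1/2}$. If $\Theta_b\le\frac12$, then $H>e_1(\frac12)>e_1(\theta)=e$. If $\Theta_b>\frac12$, then $-M<H$, and $e_1(\theta)<N_b\le H$ whenever $e_1$ is defined.
\end{proof}

We now cut off $e$ in phase space. Set
\begin{equation}\label{Lambda0}
\Lambda_0=H+W_0,\qquad W_0=M-\varrho\,(e+M)-s\,\sgn(p)\,w,
\end{equation}
where $\varrho,w\in[0,1]$ are chosen in one of two ways.

\emph{General tube.} We take $w=0$, and for $\varrho$ a smooth function of $\Theta_0$, equal to $1$ on $\cN_{1/2}$ and to $0$ outside $\cN_{3/4}$.

\emph{Open-ended tube.} We take for $\varrho$ a smooth function of $H$, equal to $1$ for $H\le R$ and to $0$ for $H\ge2R$. We take $w=\big(w_1(y,\mu)w_2(H)\big)^4$, where $w_1$ is a compactly supported cut-off equal to $1$ on the support of $e+M$, and $w_2$ is a cut-off equal to $1$ on $[R,2R]$ and supported in $(R/2,3R)$. The constant $R$ is so large that $\cN_1\subset\{H<R/2\}$, that $|p|\ge1$ on the support of $w$, and that $\Lambda_0\ge1$ for $H\ge R/2$. The last term of \eqref{Lambda0} is the escape function.

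In both cases $W_0-M$ has compact support in $\cO\times\R^3$ and extends smoothly by zero to $\overline\Omega\times\R^3$. For an open-ended tube this uses that $\cO$ is relatively open in $\overline\Omega$. By Lemma~\ref{l:e} and compactness, $\Lambda_0\gtrsim1+|v|^2$ outside $\cN$. Moreover
\begin{equation}\label{escape}
\Tp\Lambda_0=-|p|\,w .
\end{equation}
Regard $W_0$ as a function of $(t,x,p,\mu,\theta)$. Then $\partial_pW_0$ is bounded and vanishes on $\cN_{1/2}$. For an open-ended tube,
\begin{equation}\label{w34}
|\partial_pW_0|\lesssim w^{3/4}.
\end{equation}

\begin{lemma}\label{l:weight}
There are $R_1>0$ and a smooth function $\Lambda=H+W$ of $(t,x,v,\theta)$ such that, uniformly for $\theta\in I$:
\begin{enumerate}
\item[(a)] $W=W_0+O(\eps)$ in $C^1$, $W=W_0=M$ for $|v|\ge R_1$, and $\cN\subset\{|v|<R_1\}$;
\item[(b)] $\Lambda=m^\eps\,(\Theta_\app-\theta)$ on $\cN$ with $1\lesssim m^\eps\lesssim1$, and $\Lambda\gtrsim1+|v|^2$ outside $\cN$;
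\item[(c)] $\big|\cL\Lambda+\eps^{-1}|p|w\big|\lesssim|\Lambda|+\eps^2\one_\cN$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Lambda^{\rm out}=\Lambda_0-\eps\,\cG^{-1}(1-\Pi)\cT\Lambda_0$. Note that $\cT\Lambda_0=\cT W_0$ has compact support in $\cO\times\R^3$. On $\cN_{1/2}$ let $m^\eps=m+\eps m^\sharp$ and $\Lambda^{\rm inn}=m^\eps(\Theta_\app-\theta)$.

On $\cN_{1/2}$ both functions equal $\Lambda_0$ at order zero, and their coefficients of $\eps$ have the same image $-\cT\Lambda_0$ under $\cG$. So $\Lambda^{\rm inn}-\Lambda^{\rm out}$ is $\eps$ times a gyration-invariant function, up to $O(\eps^2)$. Let $\omega$ now be a cut-off equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac13,\infty)$, and set
\[
\Lambda=\Lambda^{\rm out}+\omega(\Theta_0)(\Lambda^{\rm inn}-\Lambda^{\rm out}).
\]
Then (a) and (b) hold. Everywhere we have $\cL\Lambda=\eps^{-1}\Pi\cT\Lambda_0+O(1)$, which with \eqref{escape} and (b) gives (c) outside $\cN$. On $\cN$ we have $w=0$ and $\cL m^\eps=O(1)$. There $\cL\Lambda=(\cL m^\eps)(\Theta_\app-\theta)+m^\eps\cL\Theta_\app$, and (c) follows from Proposition~\ref{p:app}.
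\end{proof}

\subsection{Coercivity and field estimates}

Let $f=f^\eps$ be a weak solution with $f_\ini\le M_0$. Set $\delta\phi=\phi^\eps-\phi$ and $\delta E=E^\eps-E$, so that $\cL^\eps=\cL+\eps^{-1}\delta E\cdot\nabla_v$. Define
\[
f_\theta=\one_{\{f>\chi(\theta)\}},\qquad g_\theta=\one_{\{\Lambda(\cdot,\theta)<0\}},
\]
and define $f_{+,\theta}$ from $f_+$ in the same way. By monotone approximation of $\beta$, formula \eqref{green} holds for $f_\theta$ whenever $\chi(\theta)>0$, hence for $\nu$-a.e.\ $\theta$.

As functions of $\theta$, both $f_\theta$ and $g_\theta$ are indicators of half-lines unbounded above, possibly empty. Therefore
\begin{equation}\label{cake}
\int f_\theta\dd\nu=f,\qquad\int g_\theta\dd\nu=F_\app,\qquad\int|f_\theta-g_\theta|\dd\nu=|f-F_\app| .
\end{equation}
We write $\iiint$ for integration with respect to $\dd\nu\dd x\dd v$. The modulated energy is
\[
\cS=\iiint\Lambda\,(f_\theta-g_\theta)+\frac12\int|\delta E|^2,\qquad\cY=\cS+\eps^4 .
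\]
By \eqref{energy}, $\cY\in L^\infty(0,T)$.

\begin{lemma}\label{l:coerc}
We have $\displaystyle\|f-F_\app\|_{L^2}^2+\iint_{\cN^c}(1+|v|^2)f+\|\delta E\|_{L^2}^2\lesssim\cS$.
\end{lemma}

\begin{proof}
The integrand $\Lambda(f_\theta-g_\theta)$ equals $|\Lambda|\,|f_\theta-g_\theta|$. On $\cN$ we have $|\Lambda|\gtrsim|\theta-\Theta_\app|$. Since $\nu$ has a bounded density, the integral of $|\theta-\Theta_\app|$ over a set of $\nu$-measure $\lambda$ is $\gtrsim\lambda^2$. By \eqref{cake} this gives $|f-F_\app|^2$. Outside $\cN$ we have $g_\theta=0$, $\Lambda\gtrsim1+|v|^2$ and $f^2\le M_0f$.
\end{proof}

Consider the two densities
\[
d=\int_{|v|\le R_1}|f-F_\app|\dd v,\qquad d_{\rm out}=\int_{|v|\le R_1}f\,\one_{\cN^c}\dd v .
\]
They are bounded, so Lemma~\ref{l:coerc} gives
\begin{equation}\label{dd}
\|d\|_{L^r}\lesssim\cY^{1/r}\quad(r\ge2),\qquad\|d_{\rm out}\|_{L^r}\lesssim\cY^{1/r}\quad(r\ge1).
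\end{equation}

\begin{lemma}\label{l:field}
One can split $\delta E=E_1+E_2$ and $\eps\partial_t\delta E=A_1+A_2$ so that
\[
\|E_1\|_{H^1}+\|A_1\|_{L^2}\lesssim\cY^{1/2},\qquad\|E_2\|_{W^{1,5/3}}\lesssim\cY^{3/5},\qquad\|A_2\|_{L^{5/4}}\lesssim\cY^{4/5}.
\]
Consequently
\begin{equation}\label{pair}
\int\big(|\delta E|+|\nabla\delta E|+\eps|\partial_t\delta E|\big)\,d\dd x\lesssim\cY .
\end{equation}
\end{lemma}

\begin{proof}
Let $j^\eps=\int vf\dd v$. Testing \eqref{green} with $G\psi$, which vanishes on the wall, gives $\eps\partial_tG\rho^\eps=-G\Div j^\eps$. Hence
\[
\delta E=-\nabla G(\rho^\eps-\rho),\qquad\eps\partial_t\delta E=\nabla G\Div(j^\eps-j_\app)+\eps\nabla G\mathfrak r .
\]
For $1<r<\infty$, the operator $\nabla G$ maps $L^r$ to $W^{1,r}$ and $\nabla G\Div$ is bounded on $L^r$. Let $E_2$ and $A_2$ be the contributions of $f\one_{|v|>R_1}$. Since $f\le M_0$, the usual interpolation inequalities give
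\[
\Big\|\int_{|v|>R_1}f\dd v\Big\|_{L^{5/3}}^{5/3}+\Big\|\int_{|v|>R_1}|v|f\dd v\Big\|_{L^{5/4}}^{5/4}\lesssim\iint_{|v|>R_1}|v|^2f\lesssim\cY .
\]
By \eqref{res}, the remaining densities and currents are $O(d+\eps^2)$. This proves the bounds. Then \eqref{pair} follows from H\"older's inequality and \eqref{dd} with $r=2$, $5/2$ and $5$.
\end{proof}

\subsection{Evolution of the modulated energy}

\begin{proposition}\label{p:main}
Let $\gamma=4/3$ for a general tube and $\gamma=9/4$ for an open-ended tube. For a.e.\ $t\in[0,T]$,
\[
\cY(t)+\Loss^\eps(t)\lesssim\cY(0)+\int_0^t\big(\cY+\eps^{-1}\cY^\gamma\big).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the modulated energy inequality.} Expanding $\int|\delta E|^2=\int(\rho^\eps-\rho)G(\rho^\eps-\rho)$ gives
\[
\iint Hf+\frac12\int|\delta E|^2=\iint\big(\tfrac12|v|^2+V\big)f+\frac12\int\rho^\eps G\rho^\eps+\frac12\int\rho\,G\rho .
\]
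Since $\phi=V$ on the wall, \eqref{energy} becomes
\[
\Big[\iint Hf+\frac12\int|\delta E|^2\Big]_0^t+\frac1\eps\int_0^t\!\!\int_{\Sigma_+}Hf_+\dd\sigma\le\int_0^t\!\!\int\rho\,\partial_t\phi .
\]
We add to this the formula \eqref{green} for $f_\theta$ with $\psi=W$, integrated against $\nu$. Here $\cL^\eps W=\cL\Lambda-\partial_t\phi+\eps^{-1}\delta E\cdot\nabla_vW$, because $\cL H=\partial_t\phi$.

The function $\Lambda g_\theta=\min(\Lambda,0)$ is Lipschitz and compactly supported in $\Omega\times\R^3$. Therefore
\[
\frac{\mathrm d}{\mathrm dt}\iiint\Lambda g_\theta=\iiint g_\theta\,\cL\Lambda,\qquad\int g_\theta\nabla_v\Lambda\dd v=0 .
\]
Since $\nabla_vW=\nabla_v\Lambda-v$, the second identity yields
\[
\iiint g_\theta\,\delta E\cdot\nabla_vW=-\int\delta E\cdot j_\app=-\int\delta\phi\,\Div j_\app .
\]
Also $\int(\rho^\eps-\rho)\partial_t\phi=\int\delta\phi\,\partial_t\rho$. Altogether,
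\begin{multline}\label{step1}
\big[\cS\big]_0^t+\frac1\eps\int_0^t\!\!\int_I\!\int_{\Sigma_+}\Lambda f_{+,\theta}\dd\sigma\dd\nu\\
\le\int_0^t\Big(\iiint\big(\cL\Lambda+\eps^{-1}\delta E\cdot\nabla_vW\big)(f_\theta-g_\theta)-\int\delta\phi\,\mathfrak r\Big).
\end{multline}
The last integral is $O(\eps^2\|\delta E\|_{L^2})=O(\cY)$, by \eqref{res} and Poincar\'e's inequality.

\emph{Step 2: correction by the error field.} By Lemma~\ref{l:weight}(a),
\[
\nabla_vW=\partial_pW_0\,b+\partial_\mu W_0\,\frac uB+O(\eps)\one_{|v|\le R_1}.
\]
The second term contributes $\eps^{-1}\cY$ to \eqref{step1}, so it has to be removed. Set
\[
Y=\partial_\mu W_0\,\frac{v\wedge b}{B^2},\qquad\mathcal C=\eps\iiint\delta E\cdot Y\,(f_\theta-g_\theta).
\]
Then $\cG Y=-\partial_\mu W_0\,u/B$, and $|\mathcal C|\lesssim\eps\|\delta E\|_{L^2}\|d\|_{L^2}\lesssim\eps\cY$.

By Lemma~\ref{l:field}, $\delta E\in L^\infty_tW^{1,5/3}_x\cap W^{1,\infty}_tL^{5/4}_x$. As $f_\theta$ and $f_{+,\theta}$ are bounded, $E^\eps\in L^\infty_tL^2_x$, and $Y$ is compactly supported in $v$, we may take $\psi=\delta E\cdot Y$ in \eqref{green} by density.

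For the part of $\mathcal C$ that involves $g_\theta$, note that $\int Yg_\theta\dd\nu=-\int_{\Theta_\app}^0Y\chi'\dd\theta$ on $\{\Theta_\app<0\}$. It is smooth and compactly supported in $\Omega\times\R^3$, and by Proposition~\ref{p:app}
\[
\cL\int Yg_\theta\dd\nu=\int g_\theta\,\cL Y\dd\nu+O(\eps^2)\one_\cN .
\]
We obtain
\begin{multline}\label{step2}
\big[\mathcal C\big]_0^t+\frac1\eps\int_0^t\!\!\int_I\!\int_{\Sigma_+}\eps\,\delta E\cdot Y\,f_{+,\theta}\dd\sigma\dd\nu\\
=\int_0^t\Big(\iiint\eps\,\cL(\delta E\cdot Y)\,(f_\theta-g_\theta)+\iiint\delta E\cdot\nabla_v(\delta E\cdot Y)\,f_\theta+O\big(\eps^3\|\delta E\|_{L^2}\big)\Big).
\end{multline}
The last two terms are $O(\cY)$. In the sum of \eqref{step1} and \eqref{step2}, the term $\eps^{-1}\delta E\cdot\cG Y$ cancels the dangerous one:
\[
\eps^{-1}\delta E\cdot\nabla_vW+\eps\,\cL(\delta E\cdot Y)=\eps^{-1}(\delta E\cdot b)\,\partial_pW_0+O\big(|\delta E|+|\nabla\delta E|+\eps|\partial_t\delta E|\big)\one_{|v|\le R_1}.
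\]
By \eqref{cake} and \eqref{pair}, the remainder contributes $O(\cY)$. By Lemma~\ref{l:weight}(c), replacing $\cL\Lambda$ with $-\eps^{-1}|p|w$ costs $O(\cS+\eps^2\|d\|_{L^1})=O(\cY)$. Since $g_\theta=0$ on the supports of $w$ and $\partial_pW_0$, the sum of the two right-hand sides is at most $\int_0^t(C\cY+\eps^{-1}\mathcal I)$, where
\[
\mathcal I=\iiint\big((\delta E\cdot b)\,\partial_pW_0-|p|\,w\big)f_\theta .
\]

\emph{Step 3: the cut-off error.} Sobolev embeddings give $\|E_1\|_{L^6}\lesssim\cY^{1/2}$ and $\|E_2\|_{L^{15/4}}\lesssim\cY^{3/5}$. For a general tube, by \eqref{dd},
\[
\mathcal I\lesssim\int|\delta E|\,d_{\rm out}\le\|E_1\|_{L^6}\|d_{\rm out}\|_{L^{6/5}}+\|E_2\|_{L^{15/4}}\|d_{\rm out}\|_{L^{15/11}}\lesssim\cY^{4/3}.
\]
For an open-ended tube we use \eqref{w34}, the bound $w^{3/4}\le w^{11/15}$ and Young's inequality. They give $|\delta E|\,|\partial_pW_0|\le w+C|\delta E|^{15/4}\one_{\{w>0\}}$. As $|p|\ge1$ where $w>0$,
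\[
\mathcal I\lesssim\int|\delta E|^{15/4}d_{\rm out}\lesssim\|E_1\|_{L^6}^{15/4}\|d_{\rm out}\|_{L^{8/3}}+\|E_2\|_{L^{15/4}}^{15/4}\lesssim\cY^{9/4}.
\]

\emph{Step 4: the wall.} The set $\cN$ does not meet the wall. So for some $c>0$, on $\Sigma_+$,
\[
\Lambda+\eps\,\delta E\cdot Y\ge c-C\eps^2|\delta E|^2\one_{|v|\le R_1}.
\]
The sum of the boundary terms in \eqref{step1} and \eqref{step2} is therefore at least
\[
c\,\Loss^\eps(t)-C\eps\int_0^t\|\delta E\|_{L^2(\partial\Omega)}^2 .
\]
Functions in $W^{1,5/3}(\Omega)$ have traces in $L^{5/2}(\partial\Omega)$. Hence $\|\delta E\|_{L^2(\partial\Omega)}^2\lesssim\cY+\cY^{6/5}\lesssim\cY+\cY^\gamma$. We conclude by absorbing $\mathcal C=O(\eps\cY)$.
\end{proof}

\subsection{Proofs of Theorems~\ref{t:1} and~\ref{t:2}}

Let $k=0$ for Theorem~\ref{t:1} and $k=1$ for Theorem~\ref{t:2}. Write $\Theta^{[k]}=\Theta_0+k\eps\Theta_1$ and $F^{[k]}=\chi(\Theta^{[k]})$. Then $\Theta_\app-\Theta^{[k]}=O(\eps^{k+1})$ on $\cN$.

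We first bound $\cY(0)$. Let $g_\theta^{[k]}=\one_\cN\one_{\{\theta>\Theta^{[k]}\}}$. As in \eqref{cake}, and since $|\Lambda|\lesssim1+|v|^2$, at time zero we have
\[
\iiint|\Lambda|\,|f_\theta-g_\theta^{[k]}|\lesssim\delta_k .
\]
The functions $g_\theta^{[k]}$ and $g_\theta$ differ only on $\cN$, on a $\theta$-interval of length $O(\eps^{k+1})$ where $|\Lambda|\lesssim\eps^{k+1}$. So $\iiint|\Lambda|\,|g_\theta^{[k]}-g_\theta|\lesssim\eps^{2k+2}$.

For the field, let $h=|f_\ini-F^{[k]}(0)|$. It is bounded, so $\|\int h\dd v\|_{L^{6/5}}^{6/5}\lesssim\iint|v|^{3/5}h\lesssim\delta_k$. By parity, $\int F^{[k]}\dd v=\rho+O(\eps^2)$. As $\nabla G$ maps $L^{6/5}$ to $L^2$, we get $\|\delta E(0)\|_{L^2}^2\lesssim\delta_k^{5/3}+\eps^4$. Thus $\cY(0)\lesssim\delta_k+\eps^{2k+2}$.

By Proposition~\ref{p:main}, there is $C_1$ such that $\cY+\Loss^\eps\le\Phi$ a.e., where
\[
\Phi(t)=C_1(\delta_k+\eps^{2k+2})+C_1\int_0^t\big(\cY+\eps^{-1}\cY^\gamma\big).
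\]
The function $\Phi$ is Lipschitz, and $\Phi'\le2C_1\Phi$ as long as $\Phi\le\eps^{1/(\gamma-1)}$. This threshold is $\eps^3$ for a general tube and $\eps^{4/5}$ for an open-ended one. Under the assumptions of either theorem, with $c_0$ and $\eps_0$ small,
\[
C_1(\delta_k+\eps^{2k+2})\,e^{2C_1T}<\eps^{1/(\gamma-1)}.
\]
So the threshold is not reached on $[0,T]$, and
\begin{equation}\label{final}
\cY(t)+\Loss^\eps(t)\lesssim\delta_k+\eps^{2k+2}\qquad\text{for a.e.\ }t\in[0,T].
\end{equation}
Both theorems follow from Lemma~\ref{l:coerc} and $\|F_\app-F^{[k]}\|_{L^2}\lesssim\eps^{k+1}$.\qed

\begin{proof}[Proof of Proposition~\ref{p:sharp}]
Choose $t$ and $\psi\in C_c^\infty(\Omega)$ with $\int\psi\,(\rho(t)-\rho(0))\neq0$. Since $F$ is even in $v$, formula \eqref{green} gives
\[
\eps\int\psi\,\big(\rho^\eps(t)-\rho^\eps(0)\big)=\int_0^t\!\!\iint v\cdot\nabla\psi\,(f^\eps-F).
\]
By \eqref{final}, Lemma~\ref{l:coerc} and continuity in time, $f^\eps(t)\to F(t)$ in $L^1$. So the left-hand side has modulus at least $c\,\eps$ for small $\eps$. Splitting at $|v|=R_1$, the right-hand side is $O\big(\|f^\eps-F\|_{L^\infty(0,T;L^2)}+\eps^2\big)$.
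\end{proof}

\section{The asymptotic model: proof of Theorem~\ref{t:LWP}}\label{s:LWP}

The change to action variables loses derivatives of $\phi$, but the linearized system loses none on the unknown. We therefore use the Nash--Moser theorem in the following form \cite[Theorems II.3.1.1 and III.1.1.1]{Hamilton}. Let $\cP$ be a smooth tame map from an open subset of a tame Fr\'echet space to a tame Fr\'echet space. If its differential is everywhere invertible, and the family of inverses is continuous and tame, then $\cP$ is locally invertible.

\subsection{Functional setting}

Let $(\Theta^\ini,\phi^\ini)$ be a monotone state. We regard $\Theta$ as a radial function of $\zeta\in\R^2$, with $J=\pi|\zeta|^2$. Then
\[
\partial_J\Theta(\zeta)=\frac1{2\pi}\int_0^1(\Delta_\zeta\Theta)(\lambda\zeta)\,\lambda\dd\lambda .
\]
Let $\varpi(y,\mu,\zeta)$ be a radial cut-off, equal to $1$ near $\{\Theta^\ini\le1\}$ and compactly supported in the set of orbits that are trapped for $\phi^\ini$. Let $\mathcal Q$ be a large product of a closed disc in $y$, an interval $[0,\mu_1]$ and a closed disc in $\zeta$, containing the supports of $\varpi$ and $\Theta^\ini-2$.

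Consider pairs $U=(\Theta,\phi)$, with $\Theta\in C^\infty([0,T_1]\times\mathcal Q)$ radial in $\zeta$, and $\phi\in C^\infty([0,T_1]\times\overline\Omega)$ equal to $V$ on the wall. They form an affine space over a tame space. Let $\cU$ be the convex open set of pairs that stay, at each time, in a small $C^2$-neighborhood of $(\Theta^\ini,\phi^\ini)$. For $U\in\cU$, all orbits in the support of $\varpi$ are trapped, $\varpi=1$ near $\{\Theta\le1\}$, and $\partial_J\Theta>0$ on $\{\Theta\le1\}$. On $\cU$ define
\[
\cP(\Theta,\phi)=\Big(\partial_t\Theta+\nabla_y^\perp(\varpi\cH)\cdot\nabla_y\Theta,\ \ -\Delta(\phi-V)-\int\chi(\Theta_0)\dd v,\ \ \Theta|_{t=0}\Big).
\]
By \eqref{morse} and \eqref{zeta}, the chart $(s,p)\mapsto\zeta$, its inverse, $\cH$, $\tau$ and $\int\chi(\Theta_0)\dd v$ are obtained from $U$ in finitely many steps. These steps are differentiations, products, compositions, inversions of diffeomorphisms and integrations over parameters, all on fixed compact sets. Each is smooth tame \cite[Section II.2]{Hamilton}, hence so is $\cP$.

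\subsection{The linearized system}

By \eqref{var}, the equation $\mathrm d\cP(U)(\dot\Theta,\dot\phi)=(a_1,a_2,a_3)$ reads
\begin{equation}\label{lin}
\left\{\begin{aligned}
&\partial_t\dot\Theta+\nabla_y^\perp(\varpi\cH)\cdot\nabla_y\dot\Theta+\nabla_y^\perp\big(\varpi\langle\dot\phi\rangle\big)\cdot\nabla_y\Theta=a_1,\qquad\dot\Theta|_{t=0}=a_3,\\
&\cA\dot\phi=\int\chi'(\Theta_0)\,\dot\Theta\dd v+a_2,\qquad\dot\phi|_{\partial\Omega}=0,
\end{aligned}\right.
\end{equation}
where
\[
\cA\psi=-\Delta\psi+\int\Gamma\,\big(\psi-\langle\psi\rangle\big)\dd v,\qquad\Gamma=-\chi'(\Theta)\,\tau\,\partial_J\Theta\ge0 .
\]
An operator of this type is familiar from the stability theory of galaxies \cite{GL}. The weight $\Gamma$ is constant on bounce orbits, and $\dd x\dd v$ averages to $2\pi\dd y\dd\mu\dd s\dd p$. So $\langle\cdot\rangle$ is an orthogonal projection for this weight, and for $\psi\in H_0^1(\Omega)$
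\begin{equation}\label{pos}
\int\psi\,\cA\psi=\int|\nabla\psi|^2+\iint\Gamma\,\big(\psi-\langle\psi\rangle\big)^2\ge\int|\nabla\psi|^2 .
\end{equation}
This is where monotonicity is used. By the Lax--Milgram lemma, $\cA$ is invertible.

Let $\|\cdot\|_k$ be the $H^k$ norm at fixed time and $[U]_k$ the $C^k$ norm of $U$. Consider the three operators
\[
\psi\mapsto\varpi\langle\psi\rangle,\qquad\psi\mapsto\int\Gamma\,(\psi-\langle\psi\rangle)\dd v,\qquad\dot\Theta\mapsto\int\chi'(\Theta_0)\,\dot\Theta\dd v .
\]
They are made of multiplications, smooth changes of variables, averages over rotations and integrations in $(\mu,p)$ over a bounded set. By the chain rule and interpolation, there is a fixed $r$ such that each of them, say $L$, satisfies
\[
\|L\psi\|_k\le C_k\big(\|\psi\|_k+[U]_{k+r}\|\psi\|_0\big),
\]
with $C_k$ locally uniform in $U$. Elliptic regularity and \eqref{pos} then give
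\[
\|\dot\phi\|_{k+2}\le C_k\Big(\|\dot\Theta\|_k+\|a_2\|_k+[U]_{k+r}\big(\|\dot\Theta\|_0+\|a_2\|_0\big)\Big).
\]

After elimination of $\dot\phi$, system \eqref{lin} is thus a transport equation for $\dot\Theta$, perturbed by an operator that is bounded on every $H^k$. Its velocity is smooth, acts only in $y$, and vanishes near the boundary of the $y$-disc. Hence \eqref{lin} has a unique solution, and this solution is radial in $\zeta$. After increasing $r$, the standard commutator estimate gives
\[
\frac{\mathrm d}{\mathrm dt}\|\dot\Theta\|_k\le C_k\Big(\|\dot\Theta\|_k+\|a_1\|_k+\|a_2\|_k+[U]_{k+r}\big(\|\dot\Theta\|_0+\|a_2\|_0\big)\Big).
\]
Gr\"onwall's lemma, applied first with $k=0$, yields tame estimates for space derivatives. Those for time derivatives follow by induction, by differentiating \eqref{lin} in $t$ and inverting $\cA$ again. The same estimates applied to differences give continuity in $U$. So $\cP$ is locally invertible.

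\subsection{Existence and uniqueness}

The equation $\cP(U)=(0,0,\Theta^\ini)$, with $\phi(0)=\phi^\ini$, determines a formal Taylor series at $t=0$. Indeed the transport equation gives $\partial_t^j\Theta(0)$ from lower-order coefficients, and then inverting $\cA$ gives $\partial_t^j\phi(0)$. By Borel's lemma there is a smooth $U_*$ with this series, and $U_*\in\cU$ if $T_1$ is small. Then $\cP(U_*)=(a_1,a_2,\Theta^\ini)$, where $a_1$ and $a_2$ vanish to infinite order at $t=0$.

Multiply $(a_1,a_2)$ by $\omega(t/T)$, where $\omega$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. As $T\to0$ the result tends to $(a_1,a_2)$ in $C^\infty$. For small $T$ it therefore has a preimage $U\in\cU$, which solves the first two equations exactly on $[0,T]$, with $\Theta(0)=\Theta^\ini$. Both $\phi(0)$ and $\phi^\ini$ solve \eqref{Poisson} for $\Theta^\ini$, so they coincide by \eqref{pos} applied along the segment that joins them. Since $\varpi=1$ near $\{\Theta\le1\}$ and the velocity has compact support, $U$ is a monotone solution.

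Finally, take two monotone solutions with the same initial state. They have the same $\partial_t\Theta(0)$ on $\{\Theta^\ini\le1\}$, and the same $\partial_t\phi(0)$ because $\cA$ is invertible. Hence they have the same $F^{[1]}(0)$. By Theorem~\ref{t:2}, weak solutions of \eqref{VP} with this datum converge to both as $\eps\to0$. So the two solutions have the same $F$, and then the same $\phi$.\qed

\end{document}
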